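\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
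\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{On the undecidability of the constant scalar curvature condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a projective manifold for which no algorithm can decide whether a given ample class contains a K\"ahler metric of constant scalar curvature. So the existence of such metrics admits no effective numerical criterion.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold and $L$ an ample line bundle on $X$. For large $k$, the embedding given by $|kL|$ determines a pair of vectors, the resultant and the hyperdiscriminant. Paul \cite{Paul} proved that this pair governs the Mabuchi functional on Bergman metrics of exponent $k$. One motivation for his theory was to reduce the existence of a constant scalar curvature K\"ahler (cscK) metric in $c_1(L)$ to a finite computation with weights, as in the Hilbert--Mumford criterion. Paul, Sun and Zhang \cite{PSZ} showed that the natural weight criterion fails for general pairs, and Dervan and Reboulet \cite{DR} repaired it by using arcs.

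Algebraic characterizations of cscK manifolds are now known, through the work of Chen--Cheng \cite{CC}, Li \cite{Li22}, Boucksom--Jonsson \cite{BJ25}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tru}. For example, when $\Aut(X,L)$ is discrete the following conditions are equivalent:
\begin{itemize}
\item $c_1(L)$ contains a cscK metric.
\item $(X,L)$ is uniformly K-stable.
\item $(X,L)$ is uniformly K-stable with respect to arcs.
\end{itemize}
The last two conditions involve degenerations of all exponents, so neither is a finite test. The question behind the search for a numerical criterion therefore remains.

\begin{problem}\label{problem}
Is there an algorithm that decides whether an ample class on a projective manifold contains a cscK metric?
\end{problem}

We show that there is none, even on a single manifold. Recall that $\cS\subset\N$ is \emph{recursively enumerable} if some algorithm lists its elements. There are such sets for which no algorithm decides membership.

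\begin{theorem}\label{t:main}
Let $\cS\subset\N$ be recursively enumerable. There are a projective manifold $X$, defined over $\overline\Q$, and line bundles $B_0,\dots,B_D$ on $X$, such that $L_n=B_0+nB_1+\dots+n^DB_D$ has the following properties for every $n\in\N$.
\begin{enumerate}[(1)]
\item $L_n$ is ample and $(X,L_n)$ is K-semistable.
\item $c_1(L_n)$ contains a cscK metric if and only if $n\in\cS$.
\end{enumerate}
In particular, there is a projective manifold whose set of ample cscK classes is not computable.
\end{theorem}

\begin{remark}
The closest earlier results concern the boundary of the stable region. Following \cite{ACGT}, Liu \cite{Liu} found a K-polystable manifold with no cscK metric, obstructed by a convex function with an irrational crease. Tian and Zhang \cite{TZ} found a K-semistable toric surface on which the obstruction is a smooth convex function. Our obstructions are also convex functions, but deciding whether they exist is as hard as solving Diophantine equations. We know of no earlier undecidability result for Problem \ref{problem}.
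\end{remark}

Here are two consequences, for a set $\cS$ with undecidable membership. First, for a manifold over $\overline\Q$, both semistability and numerical semistability of Paul's pair at a given exponent can be decided by elimination of quantifiers. Theorem \ref{t:main} shows that no condition of this kind, imposed up to a computable exponent $k(L)$, characterizes cscK metrics. Second, a semialgebraic set meets a polynomial curve in finitely many intervals. Hence the set of cscK classes on $X$ is not semialgebraic, and cannot be described by finitely many inequalities between intersection numbers.

The proof has three steps. In Section \ref{s:convex} we encode a Diophantine equation in the existence of a convex function that is affine along prescribed segments. The passage from polynomials to matrix products is familiar from undecidability results for automata and matrix semigroups \cite{Paz,BT}. In Section \ref{s:examples} we build a family of toric varieties over a scalar-flat surface, in the language of \cite{AH}, whose version of Donaldson's functional \cite{Don} imposes these conditions. In Section \ref{s:stability} we show that this functional controls all equivariant test configurations.

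\section{A problem on convex functions}\label{s:convex}

Let $P=[-1,1]^d$ with $d\ge2$. We call $\{x\in P:|x|_\infty\ge7/8\}$ the \emph{collar}. A \emph{cell} $O$ is the intersection of $\{x\in P:\sum|x_i|\ge1/2\}$ with one of the $2^d$ closed orthants. Inequalities between vectors are meant coordinatewise, and $\one=(1,\dots,1)$.

\subsection{Bumps}
Let $\Delta\subset\R^d$ be a product of intervals with integer endpoints, and consider
\[
\psi(x)=\max_{\xi\in\Delta\cap\Z^d}(\xi\cdot x-c_\xi),\qquad c_\xi\in\Q .
\]
An exponent $\xi$ is \emph{active} at $x$ if it attains the maximum.

\begin{definition}
We call $\psi$ \emph{admissible} if the exponents active at any point of $\R^d$ are the vertices of a unimodular simplex, and if, whenever $x\in P$ and $|x_i|\ge7/8$, the exponents active at $x$ all have the same $i$-th coordinate.
\end{definition}

The first condition says that the $c_\xi$ induce a unimodular triangulation of $\Delta$. This triangulation is unchanged by small changes of the $c_\xi$. The second implies that $\psi$ is affine in $x_i$ on $[7/8,1]$ and on $[-1,-7/8]$. For example, $(\pm x_i-1/2)_+$ is admissible.

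A basis $\xi^1,\dots,\xi^d$ of $\Z^d$ is \emph{triangular} if, after permuting the coordinates and changing their signs, $\xi^i=e_i+\sum_{j>i}a_{ij}e_j$. A \emph{triangular cone} is a rational translate of $\{x:\xi^i\cdot x\le0\text{ for }i\in I\}$, where $I\subset\{1,\dots,d\}$.

\begin{lemma}\label{l:bump}
For each triangular basis there is a continuous function $\theta\ge0$ with the following properties. It is positive exactly on the interior of a rational polytope, which agrees near $0$ with $\{x:\xi^i\cdot x\le0\text{ for all }i\}$. For rational $x^0\in(-7/8,7/8)^d$ and small rational $\rho>0$, the \emph{bump} $\rho\,\theta((x-x^0)/\rho)$ is a difference of two admissible functions.

Moreover, there is $\epsilon_0>0$, independent of $\rho$, such that each of the following can be achieved by changing the coefficients of these two functions, without affecting their admissibility or their values on the collar.
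\begin{enumerate}[(a)]
\item The bump is translated by any rational $\tau$ with $|\tau|<\epsilon_0\rho$. The coefficients are affine in $\tau$.
\item The bump becomes a nonnegative function supported within $O(\rho)$ of $x^0$, with any prescribed rational mass and barycenter, within relative error $\epsilon_0$ and distance $\epsilon_0\rho$ of the original ones.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a unimodular triangulation of a box, induced by coefficients $c_\xi$, such that
\begin{enumerate}[(i)]
\item $\conv(0,\xi^1,\dots,\xi^d)$ is one of its simplices;
\item $0$ and its neighbours lie in the interior of the box;
\item the first coordinates of the vertices of any simplex differ by at most $1$.
\end{enumerate}
We use the chimney construction of \cite{HPPS} and induct on $d$, starting from a point. Suppose $(\Delta',c')$ works for the projections of $\xi^1,\dots,\xi^{d-1}$ to $\Z^{d-1}$. On $\Delta'\times[-T,T]$ put
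\[
c_{(\xi',t)}=\Lambda c'_{\xi'}+(t-\alpha(\xi'))^2 .
\]
Here the rational numbers $\alpha(\xi')$ are distinct modulo $\Z$, $\alpha(0)=1/2$, and $\alpha$ takes the projection of $\xi^i$ to a number close to $\xi^i_d$, for $i<d$. We take $T>\max|\alpha|+3$, and then $\Lambda$ large.

Fix $x_d$. In the column over $\xi'$, the best values of $t$ are the integers in $[-T,T]$ nearest to $\alpha(\xi')+x_d/2$. At most one column has two such values. After maximizing in each column we obtain $\Lambda c'$, up to a constant and an error bounded independently of $x_d$ and $\Lambda$. So the columns containing active exponents form a simplex of the triangulation of $\Delta'$. It follows that the new triangulation is unimodular and satisfies (iii). Taking $x_d=0$ gives (i). If $0$ is active then $-2\le x_d\le0$, which gives (ii).

Let $\psi$ be the resulting function, and obtain $\psi'$ by lowering $c_0$ by a small rational $s>0$. The triangulation does not change, so
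\begin{equation}\label{e:theta}
\psi'-\psi=\Big(\min\big\{s,\ \min_\xi(c_\xi-c_0+s-\xi\cdot x)\big\}\Big)_+,
\end{equation}
where $\xi$ runs over the neighbours of $0$. By (i), a translate $\theta$ of this function has the required support. When $|x_i|$ is large, every active exponent has extreme $i$-th coordinate. Hence the rescaled and translated copies of $\psi$ and $\psi'$ are admissible for small $\rho$. By (ii), neither $0$ nor its neighbours are active on the collar.

It remains to vary the coefficients of these neighbours, which we may do before rescaling. Adding $\xi\cdot\tau$ to $c_\xi$ translates \eqref{e:theta} by $\tau$. This proves (a). Next add a small number $\kappa$ to those $c_\xi$ with $\xi_1=1$. By (iii), on each line parallel to the first axis the graph of \eqref{e:theta} is a trapezoid, whose height stays fixed and whose length increases by $\kappa$. So the mass is a nonconstant affine function of $\kappa$, with rational coefficients. Together with (a), this proves (b).
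\end{proof}

\begin{lemma}\label{l:segment}
Let $C$ be a triangular cone, and let $K\subset C\cap(-7/8,7/8)^d$ be compact and convex with nonempty interior. Let $\Omega$ be a neighbourhood of $K$, and let $v$ be a nonzero rational vector with $C+v\subset C$. There is an integer combination $\gamma$ of bumps such that $\int\gamma f\ge0$ for all convex $f$. Equality implies $\partial_v^2f=0$ in the interior of $K$. Equality holds if $f$ is affine on every segment in $C\cap\Omega$ parallel to $v$.
\end{lemma}

\begin{proof}
For each subset of the inequalities defining $C$, the support of $\theta$ has a face whose tangent cone is defined by that subset. So each point of $K$ has a neighbourhood in $C$ covered by the support of an arbitrarily small bump, itself supported in $C$. Let $\phi$ be the sum of finitely many such bumps whose supports cover $K$. Replace $v$ by a small positive multiple, and put $\gamma(x)=\phi(x)-2\phi(x-v)+\phi(x-2v)$. Then
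\begin{equation}\label{e:second}
\int\gamma f=\int\phi(x)\big(f(x)-2f(x+v)+f(x+2v)\big)\,dx\ge0 .
\end{equation}
Equality holds exactly when $f$ is affine on $[x,x+2v]$ for all $x$ in the support of $\phi$.
\end{proof}

\subsection{Encoding a Diophantine equation}
By Matiyasevich's theorem \cite{Mat}, there is an integer polynomial $q_0$ such that $n\in\cS$ if and only if $q_0(n,m)=0$ for some $m\in\N^r$. We may assume $q_0$ is nonconstant. Put $q=1-q_0^2$ and $D=\deg q$. Let $\mathbf m(n,m)$ be the vector of all monomials of degree at most $D$, and put $\mathbf v=(\mathbf m,-\mathbf m)\in\Z^e$. There are matrices $A_1,\dots,A_r$ and a row vector $u$, all with nonnegative integer entries, such that
\[
A_j\mathbf v(n,m)=\mathbf v(n,m+e_j),\qquad u\,\mathbf v(n,m)=q(n,m).
\]
Let $N$ be an integer exceeding the sum of the entries of each $A_j$. Let $\mathcal A$ be the set of finite products of the matrices $A_j/N$, including the identity. With $v_n=\mathbf v(n,0)$ we have
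\begin{equation}\label{e:words}
n\in\cS\iff uAv_n>0\ \text{ for some }A\in\mathcal A .
\end{equation}
The function $g(w)=\sup_{A\in\mathcal A}(uAw)_+$ on $\R^e$ is convex, Lipschitz and nondecreasing in each coordinate. It satisfies
\[
g(A_jw/N)\le g(w),\qquad 0\le g(w)\le|u|_\infty\textstyle\sum_i(w_i)_+ .
\]

Take $d=(r+1)e+1$. Put $\|x\|=\sum\Lambda_i|x_i|$, where $\Lambda_i=2|u|_\infty$ for $i<d$ and $\Lambda_d=1$. Fix a rational $a>0$ with $\|a\one\|\le1/4$. In the rest of this section we use the coordinates
\[
y=x-a\one=(y_0,\dots,y_r,t),\qquad y_j\in\R^e,\quad t\in\R,
\]
and the linear form $\ell=\sum\Lambda_i(x_i-a)$. Consider the cones
\begin{align*}
C_0&=\{y_j\le A_jy_0\text{ for }j\ge1,\quad \ell\le uy_0\},\\
C_j&=\{Ny_0\le y_j,\quad y_i\le0\text{ for }i\ne0,j,\quad \ell\le0\}\qquad(1\le j\le r),\\
C_\pm&=\{y_i\le0\text{ for all }i,\quad \pm\ell\ge0\}.
\end{align*}
They are triangular: order the coordinates with $t$ first and $y_0$ last. Let $U=\{|y|_\infty\le a/4\}$, and define
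\begin{gather*}
K_j=C_j\cap U\quad(0\le j\le r),\qquad K_+=\conv\big(C_+\cap U,\ \tfrac12e_d\big),\\
K_-=\conv\big(C_-\cap U,\ -\tfrac32ae_1,\dots,-\tfrac32ae_d\big).
\end{gather*}

Our model function is
\[
F=\max\big\{g(y_0),\ g(y_1/N),\dots,g(y_r/N),\ \|x\|-\|a\one\|\big\}.
\]
The terms involving $g$ are at most $\|x\|/2$. So on each cell $F$ equals the last term, and is affine. Where $x\ge0$ the last term is $\ell$. The properties of $g$ show that, on small neighbourhoods of $K_0,K_j,K_+,K_-$ in their respective cones,
\begin{equation}\label{e:model}
F=g(y_0),\qquad F=g(y_j/N),\qquad F=\ell,\qquad F=0 .
\end{equation}
For the last equality, note that every linear piece of $\|x\|-\|a\one\|$ other than $\ell$ is negative on $K_-$.

We apply Lemma \ref{l:segment}, using these neighbourhoods, to the following data:
\begin{itemize}
\item $(C_j,K_j,-e_i)$, for $0\le j\le r$ and each coordinate $i$ outside the block $y_j$;
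\item $(C_\pm,K_\pm,v)$, for $d$ linearly independent rational vectors $v\in C_\pm$.
\end{itemize}
Let $\gamma$ be the sum of the resulting functions. Finally, take a small bump $\theta_*$ supported in $\{y\le0\}$, whose support has a vertex at $y=0$. With $v_*=-a\one/16$, define
\begin{gather*}
\tau_n=\epsilon(1+n)^{-D}(v_n,0,\dots,0),\\
\gamma_n(y)=\gamma(y)+\theta_*(y-\tau_n)-2\theta_*(y-\tau_n-v_*)+\theta_*(y-\tau_n-2v_*).
\end{gather*}
Here $\epsilon>0$ is rational and sufficiently small, independently of $n$. Note that $|\tau_n|_\infty\le\epsilon$ and $\ell(\tau_n)=0$. We have $\int\gamma_nf\ge0$ for every convex $f$.

\begin{proposition}\label{p:null}
Call a convex function $f$ on the interior of $P$ \emph{null} if it is affine on each cell and $\int\gamma_nf=0$. If $n\in\cS$, every null function is affine. If $n\notin\cS$, the Lipschitz function $F$ is null and is not affine.
\end{proposition}

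\begin{proof}
Suppose $n\notin\cS$. Then $g(v_n)=0$, so $F$ vanishes on $\{y\le\tau_n\}\cap U$. Together with \eqref{e:model}, this shows that $F$ is null. It is not affine, since it vanishes on $K_-$ but not on the cells.

Suppose $n\in\cS$ and $f$ is null. The Hessian of $f$ is positive semidefinite. So if $\partial_v^2f=0$ on a connected open set, then $\partial_vf$ is constant there. In particular $f$ is affine on $K_-$ and on $K_+$. Subtracting an affine function, we may assume $f=0$ on $K_-$. Then $f\ge0$ everywhere.

The interior of $K_j$ meets that of $K_-$. Hence on $K_j$ all derivatives of $f$ in directions outside the block $y_j$ vanish. By convexity and continuity, each point of $K_j$ minimizes $f$ among all points with the same block $y_j$. Thus
\begin{equation}\label{e:flow}
f(y)=0,\quad y'\in K_j,\quad y'_j=y_j\quad\Longrightarrow\quad f(y')=0 .
\end{equation}
By \eqref{e:second}, $f$ is affine on $[\tau_n,\tau_n+2v_*]$. The second half of this segment lies in $K_-$, so $f(\tau_n)=0$.

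Suppose $f$ has a zero with $y_0=w$, where $|w|_\infty\le\epsilon$. The point with blocks $(w,A_1w,\dots,A_rw)$ and $\ell=uw$ lies in $K_0$, so it is a zero by \eqref{e:flow}. The point with $y_0=A_jw/N$, $y_j=A_jw$, all other blocks zero and $\ell=0$ lies in $K_j$, so it is a zero too. Moreover $|A_jw/N|_\infty\le\epsilon$. Starting from $\tau_n$ and using \eqref{e:words}, we reach a zero of $f$ at which $\ell>0$.

The sets $K_+$ and $K_-$ share a relatively open piece of $\{\ell=0\}$. So $f=b\ell$ on $K_+$ for some $b\ge0$, and $f\ge b\ell$ everywhere. The zero just found forces $b=0$. Since $K_+$ meets the interior of the cell in the positive orthant, $f$ vanishes on that cell.

If $f$ vanishes on a cell, then on the cell adjacent to it across $\{x_i=0\}$ it equals $b'x_i$ for some $b'$. Then $f\ge b'x_i$ everywhere. Both signs of $x_i$ occur on $K_-$, so $b'=0$. Thus $f$ vanishes on all cells, and hence on their convex hull $P$.
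\end{proof}

\section{Construction of the examples}\label{s:examples}

We will choose constants $\rho,R,\beta,\eta,\delta,\epsilon$, in this order. Each of $\rho,R^{-1},\beta,\eta,\delta,\epsilon$ is rational and sufficiently small in terms of the earlier choices. None depends on $n$.

\subsection{The density}
Put $\nu^+=\sum_i(|x_i|-1/2)_+$. This function is at least $3/8$ on the collar. Each cell $O$ is the convex hull of the support of $\nu^+|_O$. The barycenter $b_O$ of $\nu^+|_O$ has coordinates $\pm(\frac12+\frac1{3d})$.

Choose bumps $\theta_O$ of scale $\rho$ with barycenter $b_O$. Choose an integer $m$ such that $m\int\theta_O$ and $\int_O\nu^+$ agree within relative error $\epsilon_0/4$. If $\rho$ is small, then every convex $f\ge0$ with $f(b_O)=0$ satisfies
\begin{equation}\label{e:robust}
m\int\theta_Of\le\frac12\int_{O'}\nu^+f,\qquad O'=O\cap\{|x|_\infty\le15/16\}.
\end{equation}
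Indeed, $b_O$ lies in the interior of a fixed simplex whose vertices are centers of balls in $O'\cap\{\nu^+>0\}$. By Jensen's inequality, $f\le C\int_{O'}\nu^+f$ on this simplex. Since $f(b_O)=0$, convexity improves the bound by a factor $O(\rho)$ on the support of $\theta_O$. The inequality \eqref{e:robust} also holds after the changes allowed by Lemma \ref{l:bump}(b).

Set
\[
\nu=\gamma_n+\nu^+-m\sum_O\theta_O=\sum_j\varepsilon_j\psi_j ,
\]
where $\varepsilon_j=\pm1$ and the $\psi_j$ are admissible. By Lemma \ref{l:bump}(a), the number of terms, the signs, and the values of the $\psi_j$ on the collar do not depend on $n$. The coefficients of the $\psi_j$ are affine in $\tau_n$.

\subsection{The base}
\begin{lemma}\label{l:surface}
There is a projective surface $S$ over $\overline\Q$ without nonzero holomorphic vector fields, with an ample cscK class $H$ and disjoint smooth curves $D_j$, such that $K_S\cdot H=0$ and $K_S\cdot D_j=\varepsilon_j$.
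\end{lemma}

\begin{proof}
Let $\Sigma$ be a curve of genus two. Mark three points of $\Sigma\times\PP^1$ with distinct coordinates in both factors, and give each the weight $1/3$. For any section, take its self-intersection, add the weights of the marked points off it, and subtract the weights of those on it. The result is positive, so this parabolic structure is stable.

By Rollin--Singer \cite[Theorem A]{RS}, the iterated blow-up associated with a stable parabolic structure with rational weights on a ruled surface over $\Sigma$ has a scalar-flat K\"ahler metric, and so does any further blow-up. In our case each marked fibre becomes a chain of rational curves with self-intersections $-3,-1,-2,-2$. Blow up one more general point, and pull back by an \'etale cover of $\Sigma$ of large degree. The resulting scalar-flat surface $S$ has arbitrarily many pairwise disjoint $(-3)$-curves and $(-1)$-curves. On these, $K_S$ has degree $1$ and $-1$ respectively.

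The surface has no nonzero holomorphic vector fields, because the blown-up points have at least three distinct $\PP^1$-coordinates. So all nearby K\"ahler classes are cscK \cite{LS}. Since $p_g(S)=0$, rational classes are dense in $K_S^\perp$, and we can choose $H$.
\end{proof}

For $x\in P$ put
\[
H_x=RH-\sum_j\psi_j(x)D_j,\qquad V(x)=\tfrac12H_x^2 .
\]
For large $R$ all the $H_x$ are ample. The purpose of the construction is the identity
\begin{equation}\label{e:nu}
-K_S\cdot H_x=\nu(x).
\end{equation}

\subsection{The fibre}
The boundary of $P$ would contribute a large term to Donaldson's functional. We reduce it by replacing each factor $[-1,1]$ with a thin polygon.

Let $h:[0,\infty)\to(0,1]$ be a rational concave piecewise linear function with successive slopes $9,8,\dots,2,\frac32,1,0$, equal to $1$ for $s\ge s_0$. Put $\varsigma=1/2$ where the slope is $3/2$, and $\varsigma=1$ elsewhere. Then $\varsigma/h\ge\frac12+c$ for some $c>0$. Define
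\[
\Phi(s)=h(0)+\int_0^s(\varsigma-h),\qquad \beta=\Phi(s_0).
\]
We can make $\beta$ positive and arbitrarily small, with $\Phi\ge\beta_0$ for some $\beta_0>0$. To see this, first use only the slope $9$ for $h(0)\le h\le1/2$ and the slope $3/2$ for $1/2\le h\le1$. Then $\Phi$ first increases and then decreases, and
\[
\beta=h(0)+\frac19\int_{h(0)}^{1/2}(1-t)\,dt-\frac1{12}.
\]
This runs from $-1/24$ to $5/12$ as $h(0)$ runs from $0$ to $1/2$. Choose a rational $h(0)$ making it small and positive, and insert the other slopes on very short intervals.

From now on we regard $h$ and $\varsigma$ as functions of $x\in[-1,1]$, through $s=(1-|x|)/\delta$. The polygon
\[
Q=\{(x,z):|x|\le1,\ |z|\le\delta h(x)\}
\]
is Delzant, since in one quadrant its normals are $(0,1)$, $(1,1)$, $(3,2)$, $(2,1)$, \dots, $(9,1)$, $(1,0)$. On its upper and lower edges the lattice measure $d\sigma$ is $\varsigma\,dx$. So the projection of $\frac1{2\delta}(d\sigma-\delta^{-1}dx\,dz)$ to the $x$-axis is the signed measure
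\[
\mu=h(0)\,(\text{unit masses at }\pm1)+\delta^{-1}(\varsigma-h)\,dx .
\]
It is supported within $s_0\delta$ of the endpoints and has mass $\beta$ at each end. Its total variation is independent of $\delta$.

Let $\Pi=Q^d$, with points $p=(x,z)$. We multiply Lebesgue measure on $\Pi$ and lattice measure on $\partial\Pi$ by $(2\delta)^{-d}$, and call the results $dp$ and $d\sigma$. The fibre of $\Pi$ over $x$ is a box $Z_x$ centered at $0$, of volume $W(x)=\prod_ih(x_i)$ in this normalization.

Consider the following signed measure on a cell $O$:
\[
\mathfrak m_O=W(\nu^+-m\theta_O)\,dx+V\sum_i\mu(dx_i)\prod_{j\ne i}h(x_j)\,dx_j .
\]
As $\beta\to0$ and then $\delta\to0$, the mass and first moments of $\mathfrak m_O+m\theta_Odx$ tend to those of $\nu^+|_O$. They are rational. They involve $V$ only on the collar, so they are unaffected by the changes in Lemma \ref{l:bump}. Also $W=1$ on the support of $\theta_O$. Hence, by Lemma \ref{l:bump}(b), we may adjust $\theta_O$ once and for all so that
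\begin{equation}\label{e:tune}
\mathfrak m_O\ \text{ vanishes on affine functions, for every cell }O .
\end{equation}

\subsection{The manifold}
Let $\pi:X\to S$, with its relatively ample $\Q$-line bundle $L$, be the relative Proj of
\[
\bigoplus_k\ \bigoplus_{(x,z)\in\Pi\cap\frac1k\Z^{2d}}\mathcal O_S(kH_x),
\]
where $k$ runs over sufficiently divisible integers. The multiplication is defined because the $\psi_j$ are convex. The torus $\T=(\C^*)^{2d}$ acts on $X$, and these summands give the weight spaces of $H^0(X,kL)$.

Away from the $D_j$, the map $\pi$ is a bundle with fibre the toric manifold of $\Pi$. Near a point of $D_j$, it is the pullback, by a local equation of $D_j$, of the toric family over $\C$ with polyhedron $\{(p,t):p\in\Pi,\ t\ge\psi_j(x)\}$.

This polyhedron is Delzant. Indeed, at a vertex let $I=\{i:|x_i|\ge7/8\}$. The active exponents agree in the coordinates in $I$. So $(x_i,z_i)$ is a vertex of $Q$ for $i\in I$, it lies on a horizontal edge for $i\notin I$, and the active exponents span a unimodular simplex of dimension $d-|I|$ in the remaining coordinates. The corresponding facet normals form a lattice basis.

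Thus $X$ is smooth. The fibres of $\pi$ are reduced, since the $\psi_j$ have integral slopes. Writing $\partial$ for the horizontal toric boundary, we get
\begin{equation}\label{e:canonical}
K_X+\partial=\pi^*K_S .
\end{equation}
For small rational $\kappa>0$ all $H_x-\kappa H$ are ample, so $L-\kappa\pi^*H$ is semiample. As $L$ is relatively ample, it is ample.

For small $\epsilon$ the normal fans of the polyhedra do not depend on $n$. So $X$ does not depend on $n$, while $L$ depends affinely on $\tau_n$. We let $L_n$ be a fixed, sufficiently divisible multiple of $(1+n)^DL$. It has the form required in Theorem \ref{t:main}, and it suffices to study $(X,L)$.

Finally, $\T$ is a maximal torus of $\Aut^0(X)$. Indeed, by Blanchard's lemma $\Aut^0(X)$ acts on $S$, necessarily trivially. So any torus in it acts faithfully on a general fibre of $\pi$, which has dimension $2d$.

\section{Stability of the examples}\label{s:stability}

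\subsection{Models}
We recall some facts from \cite{BHJ,BJ22}. Let $(Y,L)$ be a polarized manifold of dimension $l$. A \emph{model} is a smooth $\C^*$-equivariant modification $\cY$ of $Y\times\PP^1$ over $0$, with snc central fibre $\cY_0=\sum b_j\cY_j$, together with a class $\cL=L+\sum b_j\varphi_j\cY_j$. No positivity is required of $\cL$. Test configurations give models by resolution.

Each $\cY_j$ defines a valuation $v_j$ on $Y$. The model defines a filtration of the section ring and a non-Archimedean psh function:
\[
\lambda(s)=\min_j\big(v_j(s)+k\varphi_j\big)\quad\text{for }s\in H^0(Y,kL),\qquad
\phi=\sup_{k,s}\frac{\log|s|+\lambda(s)}k .
\]
Let $E(\cL)=E_L(\phi)$ be the limit of $k^{-l-1}$ times the sum of the jumping numbers of $\lambda$ on $H^0(Y,kL)$. For large $C$,
\[
E(\cL)=\frac{\vol(\cL+C\cY_0)}{(l+1)!}-C\,\frac{L^l}{l!}.
\]
So $E$ is a $C^1$ function of the class $\cL$, by \cite{BFJ}. As a function of $\phi$, it is increasing and concave.

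Write $A_Y$ for log discrepancy and $\cK=K_Y+\sum b_jA_Y(v_j)\cY_j$. Let $\nabla_{\cK}$ denote the derivative in the direction $\cK$, and let $\bar S=-lK_Y\cdot L^{l-1}/L^l$. Multiplied by $L^l/l!$, the non-Archimedean Mabuchi and $J$-functionals are
\begin{equation}\label{e:MJ}
M=\nabla_{\cK}E+\b{}\bar SE,\qquad J=\frac{L^l}{l!}\sup\phi-E .
\end{equation}
For models that are not semiample, the first formula is \cite[Theorem 1.1]{Li23}. We use two known results.
\begin{enumerate}[(A)]
\item Suppose the Futaki invariant vanishes on a maximal torus $\T$ of automorphisms of $(Y,L)$. Then $c_1(L)$ contains a cscK metric if and only if $M\ge\kappa J_\T$ on all $\T$-equivariant test configurations, for some $\kappa>0$. Here $J_\T$ is the infimum of $J$ over the twists by real cocharacters of $\T$. This is \cite[Theorem C]{Tru} with constant weights.
\item Suppose $Y$ has no nonzero holomorphic vector fields and $c_1(L)$ contains a cscK metric. Then $M\ge\sigma_0J$ on all models of all rational classes near $L$, for some $\sigma_0>0$. For $L$ itself this follows from \cite{BDL} and \cite{Tru}. For nearby classes it follows from the continuity of the stability threshold \cite{BJ23}.
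\end{enumerate}

We also need a comparison of energies on a surface. Let $\phi\le0$ be $L$-psh, and suppose that $N'$ and $\kappa L-N'$ are nef. Then
\begin{equation}\label{e:compare}
-E_L(\phi)\le-E_{L+N'}(\phi)\le-(1+\kappa)^3E_L(\phi).
\end{equation}
By approximation it suffices to check this for a semiample model. There it follows by expanding $(\cL+N')^3$, because
\[
0\ge\cL^{3-i}\cdot N'^{\,i}\ge\kappa^i\,\cL^{3-i}\cdot L^i\ge\kappa^i\,\cL^3\qquad(i=1,2).
\]

\subsection{Decomposition into weights}
Fix a $\T$-equivariant test configuration of $(X,L)$, and resolve it equivariantly. For rational $p=(x,z)\in\Pi$, its filtration restricts to a filtration on the section ring of $(S,H_x)$. Let $\phi_p$ be the associated psh function, and put
\[
G(p)=-E_{H_x}(\phi_p),\qquad f(p)=-\sup\phi_p,\qquad \cJ=G-Vf\ge0 .
\]
The filtration is multiplicative, so $f$ is convex on $\Pi$. For the same reason, $p\mapsto\phi_p$ is concave on any segment along which all the $\psi_j$ are affine. In particular $G$ is convex in $z$. Twisting and translating the test configuration subtracts an affine function from $f$, and $V$ times that function from $G$.

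Below, $M$ and $J$ on $X$ are multiplied by $(2\delta)^{-d}$, in agreement with $dp$. Relations established at rational points extend by continuity.

\begin{lemma}\label{l:slice}
Each $\phi_p$ comes from a model $\cL_p$ of $(S,H_x)$. If $M_S(p)$ denotes its Mabuchi functional, then
\begin{equation}\label{e:slice}
M=\int_\Pi\Big(M_S+\frac\nu VG\Big)dp+\int_{\partial\Pi}G\,d\sigma-\frac d\delta\int_\Pi G\,dp .
\end{equation}
The Futaki invariant of $(X,L)$ vanishes on $\T$.
\end{lemma}

\begin{proof}
The valuations $v_j$ are $\T$-invariant. Their restrictions $\bar v_j$ to $\C(S)$ are divisorial or trivial. A section of weight $kp$ is given by some $s\in H^0(S,kH_x)$. Its value under $v_j$ is $\bar v_j(s)+ka_j(p)$, where $a_j$ is continuous.

Choose one modification of $S\times\PP^1$ whose central fibre has a component for each $\bar v_j$. Give this component the coefficient $a_j(p)+\varphi_j$, taking the minimum if several indices give the same valuation. Give all other components large coefficients. This defines a continuous family of models $\cL_p$ inducing $\phi_p$.

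We have $A_{(X,\partial)}(v_j)=A_S(\bar v_j)$. Indeed, by \eqref{e:canonical}, the pair $(X,\partial)$ is crepant birational to the product of $S$ with a toric pair, and $v_j$ is toroidal over any birational model of $S$ on which $\bar v_j$ appears. Let $\tilde\partial$ be the strict transform of $\partial\times\PP^1$, and write $\cK_X$, $\cK_S$ for the classes $\cK$ of the two models. It follows that the weight spaces of the filtration of $\cL+t(\cK_X+\tilde\partial)$ carry the filtrations of $\cL_p+t\cK_S$.

The asymptotic formula for the number of sections in terms of the volume is uniform on compact sets of classes. Summing over weights therefore gives
\[
E\big(\cL+t(\cK_X+\tilde\partial)\big)=\int_\Pi E(\cL_p+t\cK_S)\,dp .
\]
Subtracting $t\tilde\partial$ from $\cL$ moves each facet of $\Pi$ inward by $t$, so $\nabla_{\tilde\partial}E=-\int_{\partial\Pi}G\,d\sigma$. By \eqref{e:nu} and \eqref{e:MJ}, $\nabla_{\cK_S}E(\cL_p)=M_S+\nu G/V$. Differentiating at $t=0$ proves \eqref{e:slice}, with $\bar S$ in place of $d/\delta$.

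Now define
\[
\cF(f)=\int_\Pi\nu f\,dp+\int_{\partial\Pi}Vf\,d\sigma-\frac d\delta\int_\Pi Vf\,dp .
\]
If $f$ depends only on $x$, then
\begin{equation}\label{e:F}
\cF(f)=\int\gamma_nf\,dx+\sum_O\int f\,d\mathfrak m_O .
\end{equation}
By \eqref{e:tune} and the symmetry in $z$, $\cF$ vanishes on all affine functions. A translate of the trivial test configuration has $M=M_S=0$, and $G$ is a constant multiple of $V$. So $\cF(1)=0$ gives $\bar S=d/\delta$. Product test configurations then have $M=\cF(f)$ with $f$ affine, so the Futaki invariant vanishes.
\end{proof}

A bar will denote the average over $Z_x$, and a subscript $0$ the value at $z=0$. Put $\cE=\bar G-G_0\ge0$, so that $\bar G=\cE+\cJ_0+Vf_0$. The main estimate is the following.

\begin{proposition}\label{p:estimate}
There is $\kappa>0$ such that every $\T$-equivariant test configuration satisfies
\[
M\ge\kappa\int_P(\cE+\cJ_0)\,dx+\kappa\sum_O\int_O\nu^+(f_0-l_O)\,dx+\int\gamma_nf_0\,dx ,
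\]
where $l_O$ is an affine function supporting $f_0$ at $b_O$.
\end{proposition}

The only delicate term is the one coming from the ends of the polygons. We treat it first.

\begin{lemma}\label{l:end}
Fix all coordinates of $p$ other than $(x_i,z_i)$, and put $z_i=0$. Suppose $f\ge0$ on the segment $1-2\eta\le x_i\le1$. Then along this segment
\[
\int_{1-2\eta}^1G\,d\mu\ge-\frac{C\delta}{\eta^2}\int_{1-2\eta}^{1-\eta}G\,dx_i ,
\]
where $C$ is independent of $\eta$, $\delta$ and the test configuration. The same holds at the other end.
\end{lemma}

\begin{proof}
The $\psi_j$ are affine on the segment, and the classes $H_x$ vary by $O(\eta)$. Choose one class $H'$ such that $H'-H_x$ and $C\eta H_x-(H'-H_x)$ are nef along the segment. The function $\tilde G=-E_{H'}(\phi_p)$ is convex and nonnegative. By \eqref{e:compare},
\[
G\le\tilde G\le(1+C\eta)G .
\]
Use the variable $s=(1-x_i)/\delta$, and fix any $s_1\in[\eta/\delta,2\eta/\delta]$. By convexity, $\tilde G'\le2\delta\,\tilde G(s_1)/\eta$ on $[0,s_0]$. Integration by parts gives
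\begin{align*}
\int\tilde G\,d\mu&=\beta_0\tilde G(0)+(\beta-\beta_0)\tilde G(s_0)-\int_0^{s_0}(\Phi-\beta_0)\tilde G'\,ds\\
&\ge\beta_0\tilde G(0)-C\frac\delta\eta\tilde G(s_1).
\end{align*}
Also $\tilde G\le\tilde G(0)+C\delta\tilde G(s_1)/\eta$ on $[0,s_0]$. Since $\mu$ has bounded total variation,
\[
\int G\,d\mu\ge(\beta_0-C\eta)\tilde G(0)-C\frac\delta\eta G(s_1).
\]
We choose $\eta$ so that $C\eta<\beta_0$, and average over $s_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:estimate}]
\textbf{Step 1: the base.} By (B) and scaling, $M_S\ge(\sigma_0/R)\cJ$ for large $R$. Convexity gives $f(x,0)\ge2f(x,z)-f(x,2z)$ for $z\in\frac12Z_x$. Average this inequality and multiply by $V$. The average of $G$ over $\frac12Z_x$ is at least $G_0$, and that of $\cJ$ is at most $2^d\bar\cJ$. Hence
\[
Vf_0\ge2G_0-2^{d+1}\bar\cJ-\bar G,\qquad\text{that is,}\qquad \cJ_0\le\cE+2^{d+1}\bar\cJ .
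\]
Put $\sigma_1=2^{-d-1}\sigma_0/R$. Since $\nu/V=O(R^{-2})$, we may choose $R$ so that $|\nu/V|\le\sigma_1/2$. Then
\begin{equation}\label{e:base}
\int_\Pi\Big(M_S+\frac\nu VG\Big)dp\ge\int_PW\Big(\nu f_0+\frac{\sigma_1}2\cJ_0-2\sigma_1\cE\Big)dx .
\end{equation}

\textbf{Step 2: the thin directions.} Let $G_i^\partial(x)$ be the average of $G$ over the two faces of $Z_x$ on which $z_i$ is extreme. Let $G_i^0(x)$ be its average over the slice $z_i=0$. Convexity in $z_i$ gives
\[
0\le\bar G-G_i^0\le\tfrac12(G_i^\partial-G_i^0).
\]
Since $\varsigma/h\ge\frac12+c$, we deduce, with $\varsigma$ and $h$ evaluated at $x_i$,
\[
\frac\varsigma hG_i^\partial-\bar G\ge\Big(\frac\varsigma h-1\Big)G_i^0+c\,(G_i^\partial-\bar G).
\]
Moreover $\sum_i(G_i^\partial-\bar G)$ is the average of $z\cdot\nabla_zG$, which is at least $\cE$. On the facets $x_i=\pm1$ we use $\bar G\ge G_i^0$. Altogether,
\begin{equation}\label{e:thin}
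\int_{\partial\Pi}G\,d\sigma-\frac d\delta\int_\Pi G\,dp\ge\frac c\delta\int_PW\cE\,dx+\sum_i\int_PG_i^0\,\mu(dx_i)\prod_{j\ne i}h(x_j)\,dx_j .
\end{equation}

\textbf{Step 3: the cells.} For small $\delta$, \eqref{e:slice}, \eqref{e:base} and \eqref{e:thin} give
\begin{equation}\label{e:sum}
M\ge\frac{\sigma_1}2\int_PW(\cE+\cJ_0)\,dx+\int\gamma_nf_0\,dx+\sum_OI_O,
\end{equation}
where
\[
I_O=\int_OW(\nu^+-m\theta_O)f_0\,dx+\sum_i\int_OG_i^0\,\mu(dx_i)\prod_{j\ne i}h(x_j)\,dx_j .
\]
By \eqref{e:tune} and the symmetry in $z$, the quantity $I_O$ is unchanged by twisting and translating. So are $\cE$ and $\cJ_0$. To estimate $I_O$ we may therefore subtract from $f$ an affine function supporting it at $(b_O,0)$. Let $l_O$ be the restriction of this function to $z=0$. Now $f\ge0$ on $\Pi$ and $f_0(b_O)=0$.

By \eqref{e:robust}, the first term of $I_O$ is at least $\frac12\int_OW\nu^+f_0$. By Lemma \ref{l:end} and $G_i^0\le\bar G$, the second is at least
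\[
-\frac{C\delta}{\eta^2}\int_{O\cap\text{collar}}W(\cE+\cJ_0+Vf_0)\,dx .
\]
On the collar $\nu^+\ge3/8$. So for small $\delta$ this error is absorbed by half of the first term of $I_O$ and half of the first term of \eqref{e:sum}. Since $W$ is bounded below by a positive constant, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Proposition \ref{p:estimate} shows that $(X,L)$ is $\T$-equivariantly K-semistable. Equivariant K-semistability for a reductive group implies K-semistability \cite[Section 5]{TZ}. This proves (1).

Suppose $n\in\cS$. We claim that there is $C$ such that every convex $f\ge0$ on $P$ with $f(0)=0$ satisfies
\begin{equation}\label{e:coercive}
\int_Pf\le C\Big(\sum_O\int_O\nu^+(f-l_O)+\int\gamma_nf\Big),
\end{equation}
for any affine functions $l_O$ supporting $f$ at the points $b_O$. If not, there is a sequence $f^k$ with $\int_Pf^k=1$ for which the bracket tends to $0$. A subsequence converges locally uniformly in the interior of $P$ to a convex function $f$, and the supporting functions $l_O^k$ converge to some $l_O$.

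We have $f=l_O$ on the support of $\nu^+|_O$, and hence on its convex hull $O$. Also $\int\gamma_nf=0$. By Proposition \ref{p:null}, $f$ is affine. Since $f\ge0$ and $f(0)=0$, both $f$ and the $l_O$ vanish. So the integral of $f^k$ tends to $0$ off the collar. It also tends to $0$ on the collar, where $\nu^+\ge3/8$. This contradiction proves \eqref{e:coercive}.

Given an equivariant test configuration, twist and translate it so that $f\ge0$ on $\Pi$ and $f(0,0)=0$. Then
\[
J_\T\le J=\int_\Pi G\,dp=\int_PW(\cE+\cJ_0+Vf_0)\,dx .
\]
Proposition \ref{p:estimate} and \eqref{e:coercive} give $M\ge\kappa'J_\T$, with $\kappa'>0$ independent of the test configuration. By (A), $c_1(L)$ contains a cscK metric.

Suppose $n\notin\cS$. Approximate the function $F$ of Proposition \ref{p:null} uniformly by rational piecewise linear convex functions $f^k(x)$. Each defines an equivariant test configuration, whose filtration on the weight space of $p$ is trivial and shifted by $-f^k(x)$. For it, $M_S=0$ and $G=Vf^k$. By Lemma \ref{l:slice}, \eqref{e:F} and \eqref{e:tune},
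\[
M=\cF(f^k)\longrightarrow\cF(F)=0 .
\]
On the other hand, $J_\T$ is at least the distance in $L^1(V\,dp)$ from $f^k$ to the affine functions. This is bounded away from $0$, because $F$ is not affine. By (A), $c_1(L)$ contains no cscK metric. This proves (2). \qed

\medskip

We close with the limits of the result. The dimension $2d+2$ of $X$ depends on the polynomial defining $\cS$, and we have not tried to make it small. The manifold $X$ is uniruled and carries a torus action. Our argument does not settle Problem \ref{problem} for surfaces or for manifolds with discrete automorphism group. Since all the $L_n$ are K-semistable, it also leaves open whether K-semistability is decidable.

\end{document}
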